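\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\proof}{\medskip\par\noindent{\it Proof.\/}\quad}
\newcommand{\qed}{{\it Q.E.D.\/}\bigskip\par}
\newcommand{\remark}{\medskip\par\noindent{\it Remark.\/}\quad}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Br}{\mathfrak{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\rd}{\partial}
\newcommand{\RH}{\mathrm{RH}}
\newcommand{\PVI}{\mathrm{P_{VI}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
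\begin{document}

\title{Painlev\'e-Calogero Systems and\\ Double Affine Hecke Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The elliptic Calogero-Moser system of a root system becomes a higher rank analogue of the sixth Painlev\'e equation when the modulus is taken as time. We establish a Riemann-Hilbert correspondence for these systems, including the exceptional ones and Takasaki's multi-component $\PVI$, at all values of the couplings. Monodromy maps a completed phase space properly and bimeromorphically onto the spectrum of the centre of the double affine Hecke algebra at $\mathsf q=1$. The map is biholomorphic for non-resonant couplings. This gives the Painlev\'e property and B\"acklund transformations that shift the couplings. We then determine exactly when the systems are irreducible. For a simply laced root system, the general solution is expressible by theta functions if the coupling is an integer. For every other coupling the Galois groupoid is the full symplectic groupoid.
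\end{abstract}

\section{Introduction}

In the elliptic form due to Painlev\'e and Manin \cite{Manin}, the sixth Painlev\'e equation $\PVI$ reads
\begin{equation}\label{manin}
(2\pi i)^2\frac{d^2q}{d\tau^2}=\frac12\sum_{m=0}^3c_m^2\,\wp'(q+\omega_m\mid\tau),
\end{equation}
where $\wp(\,\cdot\mid\tau)$ has periods $1,\tau$ and $(\omega_0,\dots,\omega_3)=(0,\frac12,\frac{1+\tau}2,\frac\tau2)$. Levin and Olshanetsky \cite{LO} recognized here a Calogero type equation whose time is the modulus. Takasaki \cite{Ta1,Ta2} passed to higher rank and obtained one such equation for each elliptic Calogero-Moser Hamiltonian. We call them \emph{Painlev\'e-Calogero systems}. For a simply laced root system the equation is
\begin{equation}\label{ade}
(2\pi i)^2\frac{d^2q}{d\tau^2}=k^2\sum_{\alpha>0}\wp'(\alpha\cdot q\mid\tau)\,\alpha .
\end{equation}
Inozemtsev's Hamiltonian, which has five couplings, gives the multi-component $\PVI$ of \cite{Ta2}.

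The geometric theory of (\ref{manin}) rests on four facts. There is a space of initial conditions on which the flow is complete \cite{Ok1}. Monodromy maps this space properly onto a cubic surface \cite{IIS}. B\"acklund transformations shift the parameters \cite{Ok2}. Finally, the equation is irreducible unless these transformations reduce it to Picard's case $c=0$ \cite{CL}.

At the end of \cite{Ta2}, Takasaki asked for an isomonodromic description of his multi-component equations and for the geometry behind it. The known answers use linear equations in one spectral variable. In type $A$ one has connections on a punctured torus \cite{LO}. For the multi-component $\PVI$, Kawakami \cite{Kaw} and Bertola, Cafasso and Rubtsov \cite{BCR} use a Fuchsian system on the sphere. Chalykh and Ryan \cite{CR}, following \cite{EGO}, identified its character variety for generic parameters in terms of a double affine Hecke algebra. For these two classical families, the Painlev\'e property and Schlesinger transformations come from the theory of connections on curves \cite{Inaba,BCR}. For the exceptional root systems there are Lax pairs on the torus \cite{Ta1}, but they do not tell us which monodromy data occur, or whether the data determine the solution.

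In this paper we prove all four facts for all root systems.
\begin{itemize}
\item There is a space of initial conditions on which the flow is complete. Monodromy maps it properly and bimeromorphically onto the spectrum of the centre of the double affine Hecke algebra at $\mathsf q=1$. For (\ref{ade}) this map is an isomorphism whenever $k\notin\mathbb Q$ (Theorem \ref{thRH}).
\item Systems with the same Hecke algebra are birationally equivalent (Theorem \ref{thB}). In particular, (\ref{ade}) is solvable by theta functions for every integer $k$. This extends the solutions of Picard and Hitchin \cite{Hit} to every root system.
\item Apart from an explicit list of couplings, for which the system reduces to theta functions or to $\PVI$, the Galois groupoid is as large as possible (Theorem \ref{thI}). For (\ref{ade}) the list is $k\in\Z$.
\end{itemize}
To our knowledge, the first two results are new for the exceptional root systems, and the third is new in every rank greater than one.

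We take the spectral variable in an abelian variety whose dimension is the rank. The linear problem is given by the elliptic Dunkl operators of Buchstaber, Felder and Veselov \cite{BFV}. Etingof and Ma \cite{EM} showed that its monodromy yields generic representations of the double affine Hecke algebra. Related constructions give autonomous Lax pairs \cite{Chal} and KZB connections \cite{TY}. The main new step is Proposition \ref{growth}, which says that the monodromy stays bounded exactly when the point stays bounded in a Calogero-Moser space of Etingof and Ginzburg \cite{EG}. This makes the monodromy map proper even when the couplings vary, so its degree can be computed at zero coupling. The use of properness to obtain the Painlev\'e property follows \cite{IIS}.

Section 2 introduces the models and the linear problem. Section 3 constructs the space of initial conditions. Sections 4, 5 and 6 prove the three theorems, and Section 7 lists what remains open. Two auxiliary arguments are given in the Appendices.

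\section{Models and their linear problem}

\subsection{Models}

Let $R$ be an irreducible root system of rank $\ell$ in a Euclidean space $\fa$, with $|\alpha|^2=2$ for long roots. Let $W$ be its Weyl group, $N=|W|$ and $V=\fa\otimes\C$. We write $s_\alpha$ for the reflection, $\alpha^\vee=2\alpha/|\alpha|^2$ and $e_\alpha=\alpha/|\alpha|$. The equation of motion for $q\in V$, with $\tau$ in the upper half plane $\HH$, is
\begin{equation}\label{eom}
\frac{dq}{d\tau}=p,\qquad (2\pi i)^2\frac{dp}{d\tau}=\sum_{\alpha>0}U_\alpha'(e_\alpha\cdot q)\,e_\alpha .
\end{equation}
There are two kinds of models.
\begin{enumerate}
\item[(I)] $R$ has type $A_\ell$ ($\ell\ge2$), $D$, $E$, $F$ or $G$. Either $r_\alpha=1$ for all roots (untwisted model) or $r_\alpha=2/|\alpha|^2$ (twisted model). The couplings $k_\alpha\in\C$ are $W$-invariant, and
\begin{equation}\label{pot}
U_\alpha(x)=\frac{2k_\alpha^2}{|\alpha|^2}\,\wp(r_\alpha|\alpha|x\mid r_\alpha\tau).
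\end{equation}
\item[(II)] $R=B_\ell$ ($\ell\ge1$) and $r_\alpha=1$. The long roots have the potential (\ref{pot}), with a coupling called $k_4$. The short roots have
\[
U_\alpha(x)=\frac12\sum_{m=0}^3c_m^2\,\wp(x+\omega_m\mid\tau),\qquad c_m=\frac12\sum_{n=0}^3\epsilon_{mn}k_n ,
\]
where $\epsilon_{mn}=1$ if $mn=0$ or $m=n$, and $\epsilon_{mn}=-1$ otherwise.
\end{enumerate}
The map $(k_0,\dots,k_3)\mapsto(c_0,\dots,c_3)$ is an involution. Model (II) is the multi-component $\PVI$ of \cite{Ta2}, with $g_m^2=-c_m^2/2$ and $g_4^2=-k_4^2/2$. It contains the models of types $B$, $C$ and $BC$. We write $k$ for the collection of all couplings.

\subsection{Lattices and building blocks}

Let $\Lambda_1$ and $\Lambda_2$ be the lattices spanned by the vectors $\alpha$ and $r_\alpha\alpha$ respectively, and let $\Lambda_i^*$ be their duals. Put
\[
\Gamma=\Lambda_1\oplus\tau\Lambda_2,\quad \Gamma'=\Lambda_2^*\oplus\tau\Lambda_1^*,\quad \hW=W\ltimes\Gamma,\quad \hW'=W\ltimes\Gamma'.
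\]
A dot over a lattice point or a half period denotes its coefficient of $\tau$. The group $\hW'$ preserves (\ref{eom}), acting by $(q,p)\mapsto(wq+\gamma',wp+\dot\gamma')$. The group $\hW$ acts on a spectral variable $\lambda\in V$.

A \emph{mirror} is the fixed hyperplane of a reflection in one of these groups. The mirrors of $\hW$ are $\alpha^\vee\cdot\lambda\in\Z+r_\alpha\tau\Z$. We attach the coupling $k_\alpha$ to them, except that in (II) the mirrors $\lambda_j\in\omega_n+\Z+\tau\Z$ carry $k_n$.

Let $\phi(x,z\mid\tau)=\theta_1'(0)\theta_1(x+z)/(\theta_1(x)\theta_1(z))$, where $\theta_1$ is the odd theta function. Define
\begin{align*}
\Phi_\alpha(x,z)&=k_\alpha|\alpha^\vee|\,\phi(r_\alpha|\alpha|x,|\alpha^\vee|z\mid r_\alpha\tau)&&\text{for the terms (\ref{pot})},\\
\Phi_\alpha(x,z)&=\sum_{n=0}^3k_ne^{-4\pi i\dot\omega_nx}\phi(2x,z-\omega_n\mid\tau)&&\text{for the short roots of (II)}.
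\end{align*}
These functions have the following properties (Appendix A).
\begin{enumerate}
\item[($\Phi$1)] $\Phi_\alpha(-x,-z)=-\Phi_\alpha(x,z)$. The shift $z\to z+e_\alpha\cdot\gamma$, $\gamma\in\Gamma$, multiplies $\Phi_\alpha$ by $e^{-4\pi i(e_\alpha\cdot\dot\gamma)x}$. The shift $x\to x+e_\alpha\cdot\gamma'$, $\gamma'\in\Gamma'$, multiplies it by $e^{-4\pi i(e_\alpha\cdot\dot\gamma')z}$.
\item[($\Phi$2)] All poles are simple. They lie at $z=\omega$, where $e_\alpha\cdot\lambda=\omega$ is a mirror of $\hW$, and at $x=\omega$, where $e_\alpha\cdot q=\omega$ is a mirror of $\hW'$. The residues are $ke^{-4\pi i\dot\omega x}$ and $ce^{-4\pi i\dot\omega z}$ respectively. Here $k$ is the coupling of the mirror, and $c$ is a $\hW'$-invariant function of the mirror, linear in the couplings.
\item[($\Phi$3)] $\Phi_\alpha(x,z)\Phi_\alpha(-x,z)+2U_\alpha(x)$ does not depend on $x$.
\end{enumerate}

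\subsection{Zero-curvature representation}

We use $N\times N$ matrices indexed by $W$. A function $f(q,p)$ stands for the diagonal matrix with entries $f(wq,wp)$, and $u\in W$ acts by $(uv)_w=v_{u^{-1}w}$. Thus $uf(q,p)=f(u^{-1}q,u^{-1}p)u$. For $h\in\hW$ with $h\lambda=u\lambda+\gamma$, put
\[
g(h)=e^{-2\pi i\dot\gamma\cdot q}\,u .
\]
This is a representation of $\hW$. With $x_\alpha=e_\alpha\cdot q$ and $z_\alpha=e_\alpha\cdot\lambda$, define
\begin{align*}
L&=-2\pi i\,p\cdot d\lambda+\sum_{\alpha>0}\Phi_\alpha(x_\alpha,z_\alpha)s_\alpha\,dz_\alpha ,\\
\Omega&=L+\frac{1}{4\pi i}\sum_{\alpha>0}(\rd_x\Phi_\alpha)(x_\alpha,z_\alpha)s_\alpha\,d\tau .
\end{align*}
The first assertion below is due to \cite{BFV,EM}.

\begin{proposition}\label{lax}
For fixed $(\tau,q,p)$ the system $d\Psi=L\Psi$ is integrable. Along a curve $q(\tau)$ with $p=dq/d\tau$, the system $d\Psi=\Omega\Psi$ is integrable if and only if (\ref{eom}) holds.
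\end{proposition}

\proof
Every point $(\tau,q,p)$ lies on such a curve. Property ($\Phi$1), its $x$-derivative and $p=dq/d\tau$ give
\begin{equation}\label{equiv}
h^*\Omega=g(h)\Omega g(h)^{-1}+dg(h)\,g(h)^{-1}\qquad(h\in\hW).
\end{equation}
We first show that $F=d\Omega-\Omega\wedge\Omega$ has no poles. Consider a generic point of a mirror $\zeta=z_\alpha-\omega=0$, with reflection $\sigma$. The gauge transformation $e^{2\pi i\dot\omega x_\alpha}$ changes $g(\sigma)$ into $s_\alpha$. By ($\Phi$2) it changes $\Omega$ into $ks_\alpha\,d\zeta/\zeta+\Omega_0$ with $\Omega_0$ holomorphic. By (\ref{equiv}), the pull-back of $\Omega_0$ to the mirror commutes with $s_\alpha$. Hence $(d\zeta/\zeta)\wedge[s_\alpha,\Omega_0]$ is holomorphic. So $F$ is holomorphic outside codimension two, and therefore everywhere.

An off-diagonal entry of a $d\lambda\wedge d\lambda$ component of $F$ is a holomorphic section of a topologically trivial line bundle on $V/\Gamma$. For generic $q$ this bundle is not trivial, so the entry vanishes. It vanishes for all $q$ by continuity. The same argument then applies to the $d\tau\wedge d\lambda$ components.

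In $\Omega\wedge\Omega$, only the products $s_\alpha s_\alpha$ contribute to the diagonal. The diagonal part of $F$ is therefore
\[
-d\tau\wedge\Bigl(2\pi i\frac{dp}{d\tau}\cdot d\lambda+\frac1{4\pi i}\sum_{\alpha>0}\rd_x\bigl[\Phi_\alpha(x,z_\alpha)\Phi_\alpha(-x,z_\alpha)\bigr]_{x=x_\alpha}dz_\alpha\Bigr).
\]
By ($\Phi$3), this vanishes exactly when (\ref{eom}) holds.
\qed

\subsection{Monodromy and the Hecke algebra}

Let $\Br$ be the orbifold fundamental group of $(V\setminus\text{mirrors})/\hW$. It does not depend on $\tau\in\HH$. An element consists of $h\in\hW$ and a path from the base point $\lambda_0$ to $h\lambda_0$. Parallel transport for $d\Psi=L\Psi$, followed by $g(h)^{-1}$, defines the monodromy
\[
\rho:\Br\longrightarrow GL_N(\C).
\]
By ($\Phi$1), its conjugacy class depends only on the $\hW'$-orbit of $(q,p)$. By Proposition \ref{lax} and (\ref{equiv}), this class is constant along solutions of (\ref{eom}).

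Let $T$ be a positive half turn around a mirror with coupling $k$. If $2k\notin\Z$, then $\rho(T)$ is conjugate to $s_\alpha e^{\pi iks_\alpha}$. By continuity, for all $k$ the representation $\rho$ satisfies
\begin{equation}\label{hecke}
T^2=(t-t^{-1})T+1,\qquad t=e^{\pi ik}.
\end{equation}
Let $H$ be the quotient of $\C[t^{\pm1}]\Br$ by these relations, with one indeterminate $t$ for each coupling. Let $H_k$ be its specialization at $t=e^{\pi ik}$.

By van der Lek's theorem, $H$ is the double affine Hecke algebra at $\mathsf q=1$; see \cite{Ion,Et,EM}. In case (II) it is Sahi's algebra. We quote two standard facts, the Poincar\'e-Birkhoff-Witt theorem and the localization given by the intertwiners \cite{Cher,Sahi,Ion,Ob,CR}.
\begin{enumerate}
\item[(H1)] $H$ contains the group algebras $\C[X]$, $\C[Y]$ of $\Lambda_1$, $\Lambda_2$ and the finite Hecke algebra $H_W$. Multiplication $\C[X]\otimes H_W\otimes\C[Y]\to H$ is bijective. The subalgebras $\C[X]^W$ and $\C[Y]^W$ are central.
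\item[(H2)] There is $\delta\in\C[t^{\pm1}][X]^W$, nonzero for every value of $t$, such that $W$ acts freely where $\delta\ne0$ and
\[
H[\delta^{-1}]\cong\C[t^{\pm1}][X][P][\delta^{-1}]\rtimes W .
\]
Here $\C[P]$ is another copy of the group algebra of $\Lambda_2$. The same holds with the roles of $X$ and $Y$ exchanged.
\end{enumerate}
Thus $H$ and $H_k$ are finite over their centres. Where $\delta\neq0$, each central character belongs to exactly one representation of dimension $N$, and that representation is irreducible. Our space of monodromy data is the spectrum of the centre,
\[
\cB_k=\Spec Z(H_k).
\]
By (H1) and (H2) it is an irreducible affine variety of dimension $2\ell$.

It is also normal, by an argument of Oblomkov \cite{Ob}. Indeed, $H_k$ is a reflexive module over $\C[X]^W\otimes\C[Y]^W$. So is its centre, which is the kernel of the commutators with a set of generators. By (H2), $\cB_k$ is smooth outside the codimension two locus $\delta(X)=\delta(Y)=0$. Normality follows.

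\section{Space of initial conditions}

Let $\cM^0$ be the quotient by $\hW'$ of the set of $(k,\tau,q,p)$ such that $q$ has trivial stabilizer. We now add the points at which particles collide. The result is the space attached to Etingof's sheaf of Cherednik algebras \cite{Et}, but we shall glue it directly.

\subsection{Local models}

Fix $\tau_0\in\HH$ and $a,b\in\fa$. The stabilizer $W_0$ of $a+b\tau$ in $\hW'$ is independent of $\tau$. It embeds in $W$ and acts linearly on
\[
x=q-a-b\tau,\qquad y=p-b .
\]
The classical rational Cherednik algebra $\mathsf A_c$ is generated by $\C[x]$, $W_0$ and the Dunkl elements
\[
D_\xi=-2\pi i\,\xi\cdot y+\sum_\sigma c_\sigma\frac{\xi\cdot e_\sigma}{e_\sigma\cdot x}\,\sigma\qquad(\xi\in V).
\]
The sum runs over the reflections in $W_0$, $e_\sigma$ is a unit normal of the mirror, and $c_\sigma$ is given by ($\Phi$2). We use the following results of \cite{EG}.
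\begin{enumerate}
\item[(C1)] The $D_\xi$ commute. The algebra $\mathsf A_c$ is a finite module over its central subalgebra $\C[x]^{W_0}\otimes\C[D]^{W_0}$.
\item[(C2)] The centre $Z_c$ is a normal domain. It consists of $W_0$-invariant functions of $(x,y)$ and is closed under the canonical Poisson bracket. Where $x$ has trivial stabilizer, $\Spec Z_c$ is the quotient of the $(x,y)$-space by $W_0$.
\item[(C3)] These statements also hold with indeterminate $c$, and the varieties $\Spec Z_c$ form a flat family.
\end{enumerate}
A \emph{chart} is the part $|x|<\varepsilon$ of this family, taken over all $k$ and over $|\tau-\tau_0|<\varepsilon$. It is a normal complex space. For small $\varepsilon$, the corresponding part of $\cM^0$ is the complement of an analytic subset of the chart, and is dense in each fibre over $(k,\tau)$.

\subsection{The linear problem in a chart}

Let $E_j$ be the diagonal projector onto the coset $j=w_jW_0$, and let $Q_\xi=\mathrm{diag}(\xi\cdot wx)$. For $w\in j$, write
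\[
e^{4\pi i(e_\alpha\cdot wb)z}\,\Phi_\alpha\bigl(e_\alpha\cdot w(a+b\tau)+u,\,z\bigr)=\frac{c_{\alpha j}}u+h_{\alpha j}(u,z).
\]
By ($\Phi$1) the left side depends only on the coset $j$. By ($\Phi$2), $c_{\alpha j}$ is the constant $c$ of the mirror through $w(a+b\tau)$ orthogonal to $\alpha$, or zero if there is no such mirror. The function $h_{\alpha j}$ is holomorphic for $|u|<\varepsilon$.

The gauge transformation $\mathrm{diag}(e^{2\pi i\,wb\cdot\lambda})$ changes $L$ into
\begin{equation}\label{Lchart}
\tilde L=\mathbf D_{d\lambda}+\sum_{\alpha>0}\sum_jh_{\alpha j}(Q_{e_\alpha},z_\alpha)E_js_\alpha\,dz_\alpha ,
\end{equation}
where
\[
\mathbf D_\xi=-2\pi i\,\mathrm{diag}(\xi\cdot wy)+\sum_{c_{\alpha j}\ne0}c_{\alpha j}(\xi\cdot e_\alpha)\,(Q_{e_\alpha}|_j)^{-1}E_js_\alpha .
\]
It leaves $g|_W$ unchanged. For $\gamma=\gamma_1+\tau\gamma_2\in\Gamma$, it changes $g(\gamma)$ into
\begin{equation}\label{gchart}
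\tilde g(\gamma)=\sum_j\chi_j(\gamma)E_j\,e^{-2\pi iQ_{\gamma_2}},\qquad \chi_j(\gamma)=e^{2\pi i(\gamma_1\cdot w_jb-\gamma_2\cdot w_ja)} .
\end{equation}

The matrix $\mathbf D_\xi$ is block diagonal, and its $j$-th block is the Dunkl element $D_{w_j^{-1}\xi}$. Hence the matrices
\begin{equation}\label{tuple}
\mathbf D_\xi,\quad Q_\xi,\quad E_j,\quad u\in W
\end{equation}
are the values at $(x,y)$ of fixed matrices with entries in $\mathsf A_c$. This is the block structure of Bezrukavnikov and Etingof \cite{BE}. Formulas (\ref{Lchart}) and (\ref{gchart}) express the linear problem continuously in terms of the tuple (\ref{tuple}), and they are compatible with simultaneous conjugation of the tuple.

\subsection{Growth of monodromy}

\begin{lemma}\label{conj}
Consider a sequence of finite tuples of $N\times N$ matrices along which the trace of each word is bounded. After conjugating each tuple, one can extract a convergent subsequence.
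\end{lemma}

\proof
Conjugate each tuple so that its norm is at most $1$ plus twice the infimum over its conjugacy class. Suppose that these norms are unbounded. Dividing by them, we find a limit tuple in which every nonempty word has trace zero. Such a tuple is strictly triangular in some basis, so it has a conjugate of norm less than $1/4$. This contradicts the choice of the conjugates.
\qed

\begin{proposition}\label{growth}
Consider a sequence of points of $\cM^0$ in a chart, along which $(k,\tau,x)$ converges within the domain of the chart. The sequence is relatively compact in the chart if and only if $\tr\rho(\beta)$ is bounded along it for each $\beta\in\Br$.
\end{proposition}

\proof
Suppose that the sequence is relatively compact. By (C1) and (C3), every word in (\ref{tuple}) is integral over the centre, so its eigenvalues are bounded. By Lemma \ref{conj}, every subsequence has a further subsequence along which conjugates of (\ref{tuple}) converge. Along it, $\tilde g$ converges and $\tilde L$ converges locally uniformly off the mirrors. The monodromy then converges, so its traces are bounded.

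Now suppose that the sequence is not relatively compact. Let $M$ be the largest modulus of an eigenvalue of $\mathbf D_\xi$, with $\xi$ running over a basis of $V$. By (C1) we may assume that $M\to\infty$. The matrices $\mathbf D_\xi/M$ belong to the point $(c/M,x,y/M)$, which stays bounded by (C1). So we may assume that, after conjugation, the tuple $(\mathbf D_\xi/M,Q_\xi,E_j,u)$ converges.

The limits $\mathbf D^\infty_\xi$ commute and have a nonzero joint eigenvalue. They commute with the limits of the $E_j$. They also commute with the limits of the $Q_\eta$, because $[\mathbf D_\xi,Q_\eta]$ is a combination of the $E_js_\alpha$ with bounded coefficients. Since $\Gamma$ spans $V$ over the reals, there is $\gamma\in\Gamma$ such that $\mathbf D^\infty_\gamma$ has an eigenvalue with positive real part.

Write $\C^N=F_+\oplus F_-$, where $F_+$ is the sum of the generalized eigenspaces of $\mathbf D^\infty_\gamma$ with positive real part and $F_-$ is the sum of the others. Choose $\kappa>0$ and a Hermitian metric with $F_+\perp F_-$ such that
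\[
\mathrm{Re}(\mathbf D_\gamma^\infty v,v)\ge3\kappa|v|^2\ \text{ on }F_+,\qquad \mathrm{Re}(\mathbf D_\gamma^\infty v,v)\le\kappa|v|^2\ \text{ on }F_- .
\]
Let $K_\eta$ be the cone $|v_-|\le\eta|v_+|$. The matrices $\tilde g(\gamma)^{-1}$ converge to an invertible matrix that preserves $F_\pm$. Hence there is $\eta\in(0,1)$ such that they eventually map $K_\eta$ into $K_1$, and shrink $|v_+|$ on $K_\eta$ by at most a fixed factor.

For generic $\lambda_0$, the segment from $\lambda_0$ to $\lambda_0+\gamma$ misses the mirrors. On this segment the linear problem is
\[
\frac{dv}{ds}=M\bigl(\mathbf D^\infty_\gamma+o(1)\bigr)v,\qquad 0\le s\le1 .
\]
Eventually, $\log|v_+|$ increases at a rate of at least $2\kappa M$ on $K_1$. Also $\log(|v_-|/|v_+|)$ decreases at a rate of at least $\kappa M$ wherever $\eta\le|v_-|/|v_+|\le1$. So parallel transport maps $K_1$ into $K_\eta$.

The monodromy along the segment therefore maps $K_1$ into itself and multiplies $|v_+|$ by at least a constant times $e^{2\kappa M}$. Its spectral radius tends to infinity. Hence the trace of one of its first $N$ powers is unbounded.
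\qed

\subsection{Gluing}

The criterion of Proposition \ref{growth} does not refer to the chart. Therefore, over an overlap, the coordinate functions of one chart are locally bounded on the other. They extend holomorphically by normality. The charts thus glue to a normal irreducible complex space $\cM\supset\cM^0$.

We write $\cM_k$, $\cM_\tau$ and $\cM_{k,\tau}$ for its fibres. They are normal and irreducible. The space $\cM_{k,\tau}$, of dimension $2\ell$, is our \emph{space of initial conditions}.

The functions $\tr\rho(\beta)$ also extend holomorphically to $\cM$. Since $V/\hW'$ is compact and $\cM^0$ is dense, Proposition \ref{growth} gives the following.
\begin{itemize}
\item[($*$)] A subset of $\cM$ is relatively compact if it lies over a compact set of $(k,\tau)$ and each function $\tr\rho(\beta)$ is bounded on it.
\end{itemize}

\section{Riemann-Hilbert correspondence}

\subsection{Statement}

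We call $k$ \emph{non-resonant} if no nonzero integer is an integral linear combination of the couplings.

\begin{theorem}\label{thRH}
For every model and every $k$, the centre of $H_k$ acts by scalars in $\rho$. This defines a holomorphic map $\RH:\cM_k\to\cB_k$ with the following properties.
\begin{enumerate}
\item For each $\tau$, the map $\cM_{k,\tau}\to\cB_k$ is proper, surjective and bimeromorphic.
\item If $k$ is non-resonant, this map is biholomorphic.
\item System (\ref{eom}) extends to a holomorphic vector field on $\cM_k$ that preserves $\RH$. Every integral curve extends to a holomorphic section over the whole of $\HH$.
\end{enumerate}
\end{theorem}

Part 3 is the Painlev\'e property: the $W$-invariant elliptic functions of a solution $q(\tau)$ are meromorphic on $\HH$. Part 2 says that the solutions are in bijection with the points of $\cB_k$. Some condition on $k$ is needed there, since already for $\ell=1$ the Riccati solutions form compact curves.

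\subsection{Proof of Theorem \ref{thRH}}

\emph{Part 1.} We fix $\tau$ and let $k$ vary. At $k=0$ we have $H_0=\C[\hW]$ and $\cM_{0,\tau}=(V\times V)/\hW'$. The monodromy is induced from the character
\[
\gamma_1+\tau\gamma_2\longmapsto\exp 2\pi i\bigl(\gamma_2\cdot(q-\tau p)-\gamma_1\cdot p\bigr)
\]
of $\Gamma$. This formula identifies $\cM_{0,\tau}$ with $\cB_0=\mathrm{Hom}(\Gamma,\C^\times)/W$.

In particular $\rho$ is irreducible at some point of $\cM_\tau$, hence on a dense open set. Therefore $z\mapsto\tr\rho(z)/N$ is a ring homomorphism from $Z(H)$ to the holomorphic functions on $\cM_\tau$. By (H2) it defines a holomorphic map
\[
\pi:\{m\in\cM_\tau:\delta(m)\ne0\}\longrightarrow\cV=\{(k,X,P):\delta\ne0\}/W .
\]
The target is a connected manifold of the same dimension as the source. Each $\beta\in\Br$ is integral over $Z(H)$, so $\tr\rho(\beta)$ is bounded on the preimage of a compact set. By ($*$), $\pi$ is proper.

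Take a generic point of $\cV$ with $k=0$. Its preimage is a single point. There $\pi$ is a local isomorphism, because it preserves $k$ and is an isomorphism on the slice $k=0$. By properness, $\pi$ is an isomorphism over a neighbourhood of the chosen point. The source is irreducible, so $\pi$ is surjective and the finite part of its Stein factorization has degree one. Since $\cV$ is smooth, \emph{every} fibre of $\pi$ is connected.

Now fix an arbitrary $k$. The set $\{\delta\ne0\}\subset\cM_{k,\tau}$ is nonempty because $\pi$ is surjective, so it is dense. On this set $\rho$ is irreducible by (H2). Hence $Z(H_k)$ acts by scalars, and the traces define $\RH$.

The map $\cM_{k,\tau}\to\cB_k$ is proper by ($*$). Its image is closed and contains $\{\delta\ne0\}$, so it is surjective. Both spaces are irreducible of dimension $2\ell$, and the generic fibre is connected. Hence the map is bimeromorphic.

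\medskip
\emph{Part 2.} Since $\cB_k$ is normal, it suffices to show that a compact connected analytic subset $S\subset\cM_{k,\tau}$ is a point. All the functions $\tr\rho(\beta)$ are constant on $S$.

Take $m\in S$ and a chart centred at its position $q=a+b\tau$. Approach $m$ by points of $\cM^0$ with the same $(k,\tau)$, and pass to a limit of the tuple (\ref{tuple}) as in the first half of the proof of Proposition \ref{growth}. We obtain a bundle $\cE$ on $A_\tau=V/\Gamma$ with a flat logarithmic connection. Its monodromy has the constant traces just mentioned. Its residue along a mirror has square $k^2$. The limits of the $Q_\xi$ are nilpotent, so by (\ref{gchart}) the bundle $\cE$ is an iterated extension of the unitary flat line bundles $\chi_j$.

Fix a smooth curve $C\subset A_\tau$ that is transverse to the mirrors and for which $\pi_1(C)\to\Gamma$ is surjective. A generic complete intersection has these properties. The bundle $\cE|_C$ is semistable of degree zero, and its Jordan-H\"older factors are the $\chi_j|_C$.

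A composition series of the local system on the punctured curve extends to a filtration of $\cE|_C$ by subbundles. The degree of each quotient is minus the sum of its exponents, which is an integral combination of the couplings. By non-resonance this degree is zero. So the quotients are semistable of degree zero, and together they have the same Jordan-H\"older factors as $\cE|_C$.

The exponents $k$ and $-k$ do not differ by a nonzero integer. Hence each quotient is determined by its monodromy \cite{Del}. These monodromies are determined by the traces. Consequently the set of characters $\chi_j$ is the same for all $m\in S$.

This set determines $a+b\tau$ modulo $\hW'$. Thus $S$ lies in a single affine variety $\Spec Z_c$, and so it is a point.

\medskip
\emph{Part 3.} For an orthonormal basis $\xi_i$ of $\fa$, the algebra $Z_c$ contains
\[
\sum_iD_{\xi_i}^2=(2\pi i)^2\,y\cdot y-\sum_\sigma\frac{c_\sigma^2}{(e_\sigma\cdot x)^2}.
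\]
In a chart, the Hamiltonian of (\ref{eom}) is a constant multiple of this function plus a holomorphic $W_0$-invariant function of $(x,\tau)$. By (C2) the vector field is holomorphic on $\cM_k$.

It preserves $\RH$ by Proposition \ref{lax}. By ($*$), each fibre of $\RH:\cM_k\to\cB_k$ is proper over $\HH$. Integral curves therefore continue along every path in $\HH$, which is simply connected.
\qed

\section{B\"acklund transformations}

\subsection{Algebraic structure}

A point of $(V\times V)/\Gamma'$ is a line bundle on $A_\tau$ with a flat connection. These spaces form an algebraic family $\cP$ over the modular curve $\Sigma$ of level $6$, and (\ref{eom}) is an algebraic differential equation on $\cP$.

Up to isogeny, the rational functions on $\cP$ are generated by modular functions and by
\begin{equation}\label{gens}
\wp(\mu\cdot q),\qquad \wp'(\mu\cdot q),\qquad \frac{\theta_1'}{\theta_1}(\mu\cdot q)+2\pi i\,\mu\cdot p,
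\end{equation}
each divided by a modular form of suitable weight. Here $\mu$ runs over a basis of a lattice. In case (II), the functions on $\cP/W$ are the symmetric rational functions of the Painlev\'e variables $(\lambda_j,\mu_j)$ of \cite{Ta2}.

Let $\cP^0\subset\cP$ be the open set where $q$ has trivial stabilizer. The linear problem at $m\in\cP^0$ lives on the direct sum $\cE_m$ of the flat line bundles $wm$, $w\in W$. Each off-diagonal entry of $L$ is the unique logarithmic form with the prescribed residues and with values in a certain nontrivial line bundle. This is the description given in \cite{EM}. It shows that the $\cE_m$ form an algebraic family of $W$-equivariant logarithmic connections over $\cP^0$.

\remark
This description is independent of the basis of periods. Under $\RH$, continuation of solutions around loops in $\Sigma$ therefore becomes the modular action on $\cB_k$ induced by automorphisms of $\Br$. This is Cherednik's action \cite{Cher}. In particular, the nonlinear monodromy is polynomial on $\cB_k$.

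\subsection{Shifting the couplings}

\begin{theorem}\label{thB}
Let $k,k'$ be two sets of couplings for the same model. Suppose that there is a character $\epsilon:\hW\to\{\pm1\}$ such that
\[
\sin\pi k'_\sigma=\epsilon(\sigma)\sin\pi k_\sigma
\]
for every reflection $\sigma\in\hW$, where $k_\sigma$ is the coupling of its mirror. Then there is a birational transformation of $\cP/W$ over $\Sigma$ that maps the system with couplings $k$ to the system with couplings $k'$.
\end{theorem}

\proof
By (\ref{hecke}), twisting by $\epsilon$ identifies $H_k$ with $H_{k'}$, and hence $\cB_k$ with $\cB_{k'}$. By Theorem \ref{thRH}, $\psi=\RH_{k'}^{-1}\circ\RH_k$ is a bimeromorphic map over $\HH$ that intertwines the two flows. We must show that it is rational.

Let $\Delta\subset A_\tau$ be the divisor of mirrors, and let $\cE'$ be the family of connections with couplings $k'$. For $j\ge0$, let $S_j\subset\cP^0\times_\Sigma\cP^0$ be the set of pairs $(m,m')$ that admit a nonzero, $W$-equivariant, horizontal homomorphism
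\[
\cE_m\otimes\epsilon\longrightarrow\cE'_{m'}(j\Delta).
\]
The families are algebraic, so $S_j$ is constructible.

Choose a small open set $O\subset\cP^0$ on which $\delta\neq0$, such that $\RH_{k'}$ is an isomorphism over the image of $O$ and $\psi$ takes $O$ into $\cP^0/W$. For $m\in O$ the monodromy is irreducible and is determined by its central character. Since the singularities are regular, an isomorphism of monodromies is given by a meromorphic horizontal map \cite{Del}. Thus, for $m\in O$,
\[
(m,m')\in\bigcup_jS_j\quad\Longleftrightarrow\quad m'=\psi(m)\ \text{ modulo }W .
\]
By Baire's theorem, some $S_j$ projects dominantly to $\cP^0$. Modulo $W$, its fibres over $O$ have at most one point. So it defines a rational map, which agrees with $\psi$ on an open set and hence everywhere. The same argument applies to $\psi^{-1}$.
\qed

In particular, any coupling of a term (\ref{pot}) may be shifted by $1$, using a sign character of $W$. Any coupling that is an integer may be replaced by $0$. This gives the following.

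\begin{corollary}\label{picard}
If all couplings are integers, the general solution is $\psi(a+b\tau,b)$, with constants $a,b\in V$ and a fixed rational map $\psi$. Its $W$-invariant elliptic functions are therefore rational in the functions (\ref{gens}) evaluated at $q=a+b\tau$, $p=b$.

If $k_4\in\Z$ in model (II), the system is birationally equivalent to $\ell$ independent copies of (\ref{manin}), taken up to permutation.
\end{corollary}

For $\ell=1$ and $k=(1,0,0,0)$ we have $c_m=1/2$, which is Hitchin's case \cite{Hit}. A construction of coupled solutions from uncoupled ones was carried out for the multi-component second Painlev\'e equation in \cite{BCR}.

\section{Irreducibility}

\subsection{Statement}

A \emph{frame of order $n$} is the $n$-jet of a symplectic map from $(\C^{2\ell},0)$ to a fibre of $\cP$. The flow acts on frames. An \emph{invariant} is a rational function on the space of frames that is constant along the flow.

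We call the system \emph{irreducible} if all invariants of all orders are constant. Equivalently, Malgrange's Galois groupoid is the full symplectic groupoid \cite{Mal,CD}. Finite covers do not affect this property, since the minimal polynomial of an algebraic invariant has invariant coefficients.

We say that a root is of \emph{Picard type} in the following cases.
\begin{itemize}
\item Its potential is (\ref{pot}) and $k_\alpha\in\Z$.
\item It is a short root of (II), and either $c\in(\frac12+\Z)^4$, or $c\in\Z^4$ with even sum.
\end{itemize}
All other roots are \emph{active}.

Cantat and Loray \cite{CL} proved that (\ref{manin}) is irreducible unless $c$ satisfies the second condition. If we keep only one term (\ref{pot}) in (\ref{eom}), then $r_\alpha\alpha\cdot q$ satisfies (\ref{manin}) with modulus $r_\alpha\tau$ and $c=(2k_\alpha,0,0,0)$. So the rank-one equation of any active root is irreducible.

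\begin{theorem}\label{thI}
The system is irreducible if and only if the active roots span $V$ and cannot be divided into two nonempty mutually orthogonal sets. For $\ell\ge2$, the reducible cases are therefore exactly the following:
\begin{enumerate}
\item model {\rm(I)} with all couplings integers;
\item model {\rm(II)} with $k_4\in\Z$;
\item model {\rm(II)} with $\ell=2$ and short roots of Picard type.
\end{enumerate}
\end{theorem}

The proof uses Poincar\'e's method of averaging. When the momentum is large in a generic direction orthogonal to $\alpha$, all terms of the potential except $U_\alpha$ average out. Each active root then imposes a symmetry on a limit of a given invariant. We show that these limits coincide, so that the symmetries can be combined.

\subsection{Invariants at large momentum}

Let $\ell\ge2$. Let $\cJ_n$ be the group of $n$-jets of symplectic maps of $V\times V$ that fix the origin. Using translations, we write a frame as $(\tau,q,p,J)$ with $J\in\cJ_n$. An invariant $F$ is rational in $(p,J)$, with coefficients meromorphic in $(q,\tau)$. It is unchanged by $(q,p)\mapsto(q+\gamma',p+\dot\gamma')$ for $\gamma'\in\Gamma'$. It is annihilated by
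\[
\cD=\cD_0+\sum_{\beta>0}\Bigl(f_\beta'\,e_\beta\cdot\rd_p+\sum_{j=1}^nf_\beta^{(j+1)}\,\Xi_{\beta j}\Bigr),\qquad \cD_0=\rd_\tau+p\cdot\rd_q+\Xi_0 .
\]
Here $f_\beta=U_\beta(x_\beta)/(2\pi i)^2$. The vector fields $\Xi_0$ and $\Xi_{\beta j}$ on $\cJ_n$ generate left multiplication by the flows of the Hamiltonians $p\cdot p/2$ and $-(e_\beta\cdot q)^{j+1}/(j+1)!$.

Below, ``periodic'' means invariant under $q\mapsto q+\Lambda_2^*$.

\begin{lemma}\label{rec}
Let $\fa'$ be $\fa$ or the hyperplane orthogonal to a root. Let $G$ be periodic and meromorphic in $q$, and rational in $v\in\fa'\otimes\C$. If $(v\cdot\rd_q)^2G=0$, then $G$ is invariant under translations of $q$ by $\fa'$.
\end{lemma}

\proof
For generic real $v$, the line $\mathbb Rv$ is dense in the torus $\fa'/(\fa'\cap\Lambda_2^*)$. Start at a point where $G$ is holomorphic. Along the line $G$ is affine, and the line returns arbitrarily close to its starting point at arbitrarily large times. So $G$ is constant on the line, and by density on the torus.
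\qed

Fix a root $\alpha>0$ and write $p=p'+ue_\alpha$ with $p'\perp\alpha$. For $0\le\nu\le1$, give weight $1$ to $p'$, weight $\nu$ to $u$, and weight $0$ to all other variables. A function $G$ rational in $p$ expands into homogeneous terms $G_w$ of decreasing weight $w$. We write $\deg G$ for the highest weight and $G^{[\nu]}$ for the leading term.

We need the following estimate. If $\nu>0$, $G$ is periodic and $G^{[\nu]}$ depends on $q$, then
\begin{equation}\label{lower}
\deg(p\cdot\rd_qG)\ge\deg G+\nu .
\end{equation}
For $\nu=1$ this follows at once from Lemma \ref{rec}. For $\nu<1$, put $w=\deg G$. If (\ref{lower}) fails, then
\[
p'\cdot\rd_qG_w=0,\qquad u\,e_\alpha\cdot\rd_qG_w+p'\cdot\rd_qG_{w+\nu-1}=0 .
\]
Apply $p'\cdot\rd_q$ to the second equation. By Lemma \ref{rec}, both $G_w$ and $G_{w+\nu-1}$ are constant along $\alpha^\perp$. The second equation then shows that $G_w$ is independent of $q$, a contradiction.

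\begin{lemma}\label{limit}
Let $F\ne0$ be an invariant. Its leading term $F_\infty=F^{[1]}$ depends only on $(\tau,J)$. For every $\alpha$, the function $F^{[0]}$ has degree zero in $p'$ and tends to $F_\infty$ as $u\to\infty$.
\end{lemma}

\proof
Let $0<\nu\le1$ and $d=\deg F$. Put
\[
\tilde F=F+\sum_{\beta,j}\frac{f_\beta^{(j)}}{e_\beta\cdot p}\,\Xi_{\beta j}F .
\]
Each $e_\beta\cdot p$ has degree at least $\nu$, and $\rd_p$ lowers degrees by at least $\nu$. From $\cD F=0$ we get first $\deg(p\cdot\rd_qF)\le d$, and then $\deg\cD_0\tilde F\le d-\nu$.

Let $G$ be the $q$-derivative of $\tilde F$ along a vector of $\Lambda_2^*$, and suppose that $G\neq0$. Its leading term is a nonzero derivative of a periodic function, so it depends on $q$. Differentiating the last estimate and using (\ref{lower}) gives
\[
\deg G+\nu\le\max(\deg G,\,d-\nu).
\]
Hence $\deg G\le d-2\nu$. In other words, the terms of $\tilde F$ of weight greater than $d-2\nu$ do not depend on $q$.

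For $b\in\Lambda_1^*$, the shift $(q,p)\mapsto(q+b\tau,p+b)$ affects only the denominators $e_\beta\cdot p$ in $\tilde F$. It therefore changes $\tilde F$ by terms of degree at most $d-2\nu$. Combining the two facts, we find
\[
\deg\bigl(\tilde F(q,p+b)-\tilde F(q,p)\bigr)\le d-2\nu .
\]
The term of weight $d-\nu$ in this difference is $b\cdot\rd_pF^{[1]}$ if $\nu=1$, and $(b\cdot e_\alpha)\rd_uF^{[\nu]}$ if $\nu<1$. Thus $F^{[1]}$ is independent of $(q,p)$, and $F^{[\nu]}$ is independent of $u$ for all $\nu\in(0,1]$.

If $\nu$ is slightly increased, $F^{[\nu]}$ is replaced by its leading term as $u\to\infty$. If $\nu$ is slightly decreased, it is replaced by its leading term as $u\to0$. So $F^{[\nu]}$ is locally constant in $\nu\in(0,1]$, and equals $F_\infty$ there. The same observation at $\nu=0$ gives the last assertion.
\qed

Let $\cJ_n^\alpha\subset\cJ_n$ be the subgroup of jets that act only on the plane $\Pi_\alpha=\C\alpha\times\C\alpha$. Put
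\[
\cD_\alpha=\rd_\tau+u\,e_\alpha\cdot\rd_q+\Xi_0+f_\alpha'\rd_u+\sum_jf_\alpha^{(j+1)}\Xi_{\alpha j}.
\]

\begin{lemma}\label{symm}
If $\alpha$ is active, then $F_\infty$ is invariant under left multiplication by $\cJ_n^\alpha$, and $\cD_\alpha F_\infty=0$.
\end{lemma}

\proof
Expand $\cD F=0$ with $\nu=0$. The term of weight $1$ is $p'\cdot\rd_qF^{[0]}=0$. By Lemma \ref{rec}, $F^{[0]}$ depends on $q$ only through $x_\alpha$. The term of weight $0$ can then be written
\[
\cD_\alpha F^{[0]}=-p'\cdot\rd_q\Bigl(F_{-1}+\sum_{\beta\ne\alpha}\frac{(e_\beta\cdot e_\alpha)f_\beta\,\rd_uF^{[0]}+\sum_jf_\beta^{(j)}\Xi_{\beta j}F^{[0]}}{e_\beta\cdot p'}\Bigr).
\]
The left side is annihilated by $p'\cdot\rd_q$. By Lemma \ref{rec} again, $\cD_\alpha F^{[0]}=0$.

After an isogeny, we can choose the generators (\ref{gens}) with one $\mu$ parallel to $\alpha$ and the others orthogonal to it. Taking the leading term in $p'$ is then an algebraic operation on these generators. Fix a generic $p'$. Then $F^{[0]}$ is a rational function of $J$ and of a point of a finite cover of the rank-one phase space. Its coefficients lie in the field $K$ generated by $\tau$ and quasi-modular forms.

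Let $B(\tau)$ be the free flow $(q,p)\mapsto(q+\tau p,p)$ on $\alpha^\perp\times\alpha^\perp$. For a fixed generic $J\in\cJ_n$, consider the function
\[
(\tau,x_\alpha,u,J_\alpha)\longmapsto F^{[0]}\bigl(\tau,x_\alpha,u,(J_\alpha\times B(\tau))J\bigr),\qquad J_\alpha\in\cJ_n^\alpha .
\]
Since $\cD_\alpha F^{[0]}=0$, it is an invariant of the rank-one equation, with coefficients in $K$. By \cite{CL} and Appendix B it is constant.

So $F^{[0]}$ is independent of $(x_\alpha,u)$ and is invariant under $\cJ_n^\alpha$. By Lemma \ref{limit} it equals $F_\infty$.
\qed

\subsection{Proof of Theorem \ref{thI}}

Suppose that the condition on the active roots holds. For $\ell=1$ the assertion is that of \cite{CL}, so let $\ell\ge2$.

We claim that the groups $\cJ_n^\alpha$ with $\alpha$ active generate $\cJ_n$. The Lie algebra of $\cJ_n$ is $\bigoplus_{j=2}^{n+1}S^j(V\oplus V)$ with the Poisson bracket. Suppose that the subalgebra they generate contains $S^2(V_1\oplus V_1)$, and let $\beta$ be an active root not orthogonal to $V_1$. For generic $v\in V_1\oplus V_1$ and $w\in\Pi_\beta$, the bracket $\{v^2,w^2\}$ is a nonzero multiple of $vw$. So we may replace $V_1$ by $V_1+\C\beta$.

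By the hypothesis, this process ends with all of $S^2=\mathfrak{sp}_{2\ell}$. Each $S^j$ is irreducible under $\mathfrak{sp}_{2\ell}$ and contains $S^j\Pi_\alpha$. Since $\cJ_n$ is connected, the claim follows.

Let $F\ne0$ be an invariant. By Lemma \ref{symm}, $F_\infty$ is independent of $J$, and then also of $\tau$. So $F-F_\infty$ is an invariant. If it were nonzero, it would have negative degree in $p$, contrary to Lemma \ref{limit}. Hence $F$ is constant.

Conversely, suppose that the condition fails. If the short roots of (II) are of Picard type, we may assume that $\sum c_m$ is even, since changing the sign of $c_0$ does not change the equation. Then $k_0,\dots,k_3\in\Z$. By Theorem \ref{thB}, we can replace the couplings of all roots of Picard type by zero.

The new system is either free motion, which preserves the affine structure on the fibres of $\cP$, or a product of two systems, which preserves an algebraic foliation of the fibres. Pull this structure back to the original system. Its expression in a frame is a nonconstant algebraic invariant.

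For the explicit list, note that the roots of one length form $D_4$ in $F_4$ and $A_2$ in $G_2$. In $B_\ell$ they form $D_\ell$ or $A_1^\ell$.
\qed

\subsection{Consequence for solutions}

As in Casale's treatment of the first Painlev\'e equation \cite{Cas}, a large groupoid prevents any reduction of order.

\begin{corollary}
Suppose that the system is irreducible, and let $m(\tau)$ be a solution that is Zariski dense in $\cP$. Over any differential field $K$ of meromorphic functions containing $\C(\Sigma)$, the field $K(m)$ has transcendence degree $0$ or $2\ell$.

In particular, $m$ cannot be obtained by successively solving algebraic differential equations of order less than $2\ell$. For $\ell\ge2$ it is not algebraic over any field generated by Painlev\'e transcendents.
\end{corollary}

\proof
Suppose that the transcendence degree is $d$, with $0<d<2\ell$. The locus of $m$ over $K$ is stable under the flow. So its field of definition over $\C(\Sigma)$ is a differential field, finitely generated as a field. This gives a finite-dimensional algebraic family of $d$-dimensional subvarieties of the fibres of $\cP$. The flow permutes them, and their union is dense.

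In a generic frame of order $n$, take the closure of the set of $n$-jets of the members that pass through the base point. This is a variety of jets of submanifolds of $(\C^{2\ell},0)$, and its dimension is bounded independently of $n$. Its Chow coordinates are invariants, hence constant. So the variety is stable under $\cJ_n$.

On the other hand, every $\cJ_n$-orbit of such jets has dimension at least $n$. To see this, let $T$ be the tangent space of the submanifold. Choose a linear form $l$ that is nonzero on $T$ and whose Hamiltonian vector is not in $T$. The Hamiltonians $l^2,\dots,l^{n+1}$ move the jet in independent directions. For large $n$ this is a contradiction.
\qed

\section{Concluding remarks}

For every root system, the centre of the double affine Hecke algebra plays the role that the cubic surface plays for $\PVI$. Every system falls into one of three classes. It is solvable by theta functions, or it reduces to copies of $\PVI$, or it is irreducible of order $2\ell\geq4$. The class depends on the arithmetic of the couplings, and the third class contains all but the cases listed in Theorem \ref{thI}.

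Several questions are not settled here. We have treated only the elliptic models, and not the degenerations of \cite{Ta2} that correspond to the other five Painlev\'e equations. Those should lead to confluent Hecke algebras. We have not compared the Poisson structures on the two sides of $\RH$, nor expressed the behaviour of solutions at the cusps in terms of $\cB_k$. Finally, Theorem \ref{thI} concerns generic solutions. By Theorem \ref{thRH}, the classification of algebraic solutions leads to the problem of finding the finite modular orbits in $\cB_k$.

\appendix

\section{Properties of the building blocks}

The function $\phi(x,z)$ is symmetric, and odd under $(x,z)\to(-x,-z)$. It has simple poles on the period lattice in each variable, with residue $1$ at $z=0$. It satisfies
\begin{gather*}
\phi(x,z+1)=\phi(x,z),\qquad \phi(x,z+\tau)=e^{-2\pi ix}\phi(x,z),\\
\phi(x,z)\phi(-x,z)=\wp(z)-\wp(x).
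\end{gather*}
For the terms (\ref{pot}), properties ($\Phi$1)--($\Phi$3) follow from these formulas, because $\alpha^\vee\cdot\Gamma$ and $r_\alpha\alpha\cdot\Gamma'$ lie in $\Z+r_\alpha\tau\Z$. One finds $c=2k_\alpha/(r_\alpha|\alpha|^2)$.

For the short roots of (II), property ($\Phi$1) holds for each summand, and the residues in $z$ are evident. The residue at $x=\omega_m$ is
\[
\frac12\sum_nk_n\,e^{4\pi i(\dot\omega_m\omega_n-\dot\omega_n\omega_m)}\,e^{-4\pi i\dot\omega_mz}=c_m\,e^{-4\pi i\dot\omega_mz}.
\]
The product $\Phi_\alpha(x,z)\Phi_\alpha(-x,z)=-\Phi_\alpha(x,z)\Phi_\alpha(x,-z)$ is an even elliptic function of $x$. Its polar part at $\omega_m$ is therefore $-c_m^2/(x-\omega_m)^2$. This proves ($\Phi$3).

\section{Enlarging the field of coefficients}

\begin{lemma}
Let $K$ be a differential field of meromorphic functions of $\tau$ that contains $\C(\Sigma)$ and has finite transcendence degree. If a rank-one equation is irreducible, then it has no nonconstant invariant with coefficients in $K$.
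\end{lemma}

\proof
Rescale the time so that the flow is a rational vector field. Let $E_n$ be the field of rational functions on frames of order $n$, and let $E=\bigcup E_n$. Let $I$ be the field of invariants in $KE$.

The constants of the differential field $E$ are $\C$. So $I$ and $E$ are linearly disjoint over $\C$, and $I$ has finite transcendence degree. Each $KE_n$ is algebraically closed in $KE$. Hence $I\subset KE_n$ for some $n$.

Polynomial Hamiltonian vector fields on the source $\C^2$ of the frames act on $KE$ by derivations. These derivations kill $K$ and commute with the flow, so they preserve $I$. Those that annihilate $I$ form an ideal, and this ideal contains all vector fields that vanish to order greater than $n$. Taking brackets with translations, we see that it contains all of them.

These vector fields act transitively on the frames over a given $\tau$. So an element of $I$ depends only on $\tau$. Being an invariant, it is constant.
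\qed

\begin{thebibliography}{99}

\bibitem{Manin} Yu.~I. Manin, Sixth Painlev\'e equation, universal elliptic curve, and mirror of $\mathbb P^2$, AMS Transl. (2) 186 (1998).

\bibitem{LO} A. Levin and M. Olshanetsky, Painlev\'e-Calogero correspondence, alg-geom/9706010.

\bibitem{Ta1} K. Takasaki, Elliptic Calogero-Moser systems and isomonodromic deformations, J. Math. Phys. 40 (1999), math/9905101.

\bibitem{Ta2} K. Takasaki, Painlev\'e-Calogero correspondence revisited, J. Math. Phys. 42 (2001), math/0004118.

\bibitem{Ok1} K. Okamoto, Sur les feuilletages associ\'es aux \'equations du second ordre \`a points critiques fixes de P. Painlev\'e, Japan. J. Math. 5 (1979).

\bibitem{IIS} M. Inaba, K. Iwasaki and M.-H. Saito, Moduli of stable parabolic connections, Riemann-Hilbert correspondence and geometry of Painlev\'e equation of type VI, Part I, Publ. RIMS 42 (2006).

\bibitem{Ok2} K. Okamoto, Studies on the Painlev\'e equations I, Ann. Mat. Pura Appl. 146 (1987).

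\bibitem{CL} S. Cantat and F. Loray, Dynamics on character varieties and Malgrange irreducibility of Painlev\'e VI equation, Ann. Inst. Fourier 59 (2009); Theorem 7.1 of arXiv:0711.1579.

\bibitem{Kaw} H. Kawakami, Matrix Painlev\'e systems, J. Math. Phys. 56 (2015).

\bibitem{BCR} M. Bertola, M. Cafasso and V. Rubtsov, Noncommutative Painlev\'e equations and systems of Calogero type, Comm. Math. Phys. 363 (2018).

\bibitem{CR} O. Chalykh and B. Ryan, DAHAs of type $C^\vee C_n$ and character varieties, arXiv:2410.23456.

\bibitem{EGO} P. Etingof, W.~L. Gan and A. Oblomkov, Generalized double affine Hecke algebras of higher rank, J. Reine Angew. Math. 600 (2006).

\bibitem{Inaba} M. Inaba, Moduli of parabolic connections on curves and the Riemann-Hilbert correspondence, J. Algebraic Geom. 22 (2013).

\bibitem{Hit} N.~J. Hitchin, Twistor spaces, Einstein metrics and isomonodromic deformations, J. Differential Geom. 42 (1995).

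\bibitem{BFV} V. Buchstaber, G. Felder and A. Veselov, Elliptic Dunkl operators, root systems, and functional equations, Duke Math. J. 76 (1994).

\bibitem{EM} P. Etingof and X. Ma, On elliptic Dunkl operators, Michigan Math. J. 57 (2008), arXiv:0706.2152.

\bibitem{Chal} O. Chalykh, Quantum Lax pairs via Dunkl and Cherednik operators, Comm. Math. Phys. 369 (2019).

\bibitem{TY} V. Toledano Laredo and Y. Yang, Universal KZB equations for arbitrary root systems, arXiv:1801.10259.

\bibitem{EG} P. Etingof and V. Ginzburg, Symplectic reflection algebras, Calogero-Moser space, and deformed Harish-Chandra homomorphism, Invent. Math. 147 (2002).

\bibitem{Ion} B. Ion, Involutions of double affine Hecke algebras, Compositio Math. 139 (2003).

\bibitem{Et} P. Etingof, Cherednik and Hecke algebras of varieties with a finite group action, Mosc. Math. J. 17 (2017), math/0406499.

\bibitem{Cher} I. Cherednik, Double affine Hecke algebras, Cambridge University Press, 2005.

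\bibitem{Sahi} S. Sahi, Nonsymmetric Koornwinder polynomials and duality, Ann. of Math. 150 (1999).

\bibitem{Ob} A. Oblomkov, Double affine Hecke algebras and Calogero-Moser spaces, Represent. Theory 8 (2004).

\bibitem{BE} R. Bezrukavnikov and P. Etingof, Parabolic induction and restriction functors for rational Cherednik algebras, Selecta Math. 14 (2009).

\bibitem{Del} P. Deligne, \'Equations diff\'erentielles \`a points singuliers r\'eguliers, Lecture Notes in Math. 163, Springer, 1970.

\bibitem{Mal} B. Malgrange, Le groupo\"{\i}de de Galois d'un feuilletage, Monogr. Enseign. Math. 38 (2001).

\bibitem{CD} G. Casale and D. Davy, Sp\'ecialisation du groupo\"{\i}de de Galois d'un champ de vecteurs, arXiv:2004.09122.

\bibitem{Cas} G. Casale, Une preuve galoisienne de l'irr\'eductibilit\'e au sens de Nishioka-Umemura de la premi\`ere \'equation de Painlev\'e, Ast\'erisque 323 (2009).

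\end{thebibliography}

\end{document}
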